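# The smallest eigenvalue gaps of Wigner matrices are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smallest eigenvalue gaps of a real or complex generalized Wigner matrix have the same asymptotic law as those of the GOE or GUE, with no regularity assumption on the entries. In particular, the minimum gap $\delta_{\min}$ of a uniformly random symmetric $N\times N$ sign matrix satisfies $\mathbb P(N\delta_{\min}>x)\to e^{-x^2/16}$. This answers a question of Bourgade and proves the strong form of a conjecture of Zhang. We also prove level repulsion with the optimal exponents down to the scale $N^{-3/2}$.

## 1. Introduction

Let $\beta=1$ for real symmetric matrices and $\beta=2$ for complex Hermitian matrices. The *coordinates* $A_e$ of such a matrix are $\operatorname{Re}A_{ab}$ for $a\le b$ and, if $\beta=2$, $\operatorname{Im}A_{ab}$ for $a<b$. An $N\times N$ matrix $H$ is a *generalized Wigner matrix* if its coordinates are independent and centered, and
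$$
c/N\le \operatorname{Var}H_e\le C/N,\qquad \sum_b\mathbb E|H_{ab}|^2=1,\qquad \mathbb E|\sqrt N H_e|^p\le C_p\quad\text{for all }p .
$$
Let $Z$ be the GOE or GUE matrix with density proportional to $\exp(-\beta\operatorname{Tr}Z^2/4)$. Then $G=Z/\sqrt{N-1+2/\beta}$ is a generalized Wigner matrix. Write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues of $H$, and set
$$
\Delta_i(H)=N^{\frac{\beta+2}{\beta+1}}(\lambda_{i+1}-\lambda_i).
$$

### Previous results

The limiting law of the smallest gaps was found by Vinson [V] and Ben Arous–Bourgade [BB] for the GUE, and by Feng–Tian–Wei [FTW] for the GOE. For other Wigner matrices the following was known.

* Bourgade [B] proved universality in the bulk when the entries have a density that is smooth on scale $N^{-1/4+\varepsilon}$ (real case) or $N^{-1/3+\varepsilon}$ (complex case). He asked whether smoothness is needed.
* Zhang [Z] proved universality of the smallest bulk gap for *complex* matrices whose entries are supported on sufficiently many points (ten suffice). He conjectured the real case and, in a stronger form, that two points suffice in both cases [Z, §1.3].
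* For real matrices with i.i.d. subgaussian entries, Nguyen–Tao–Vu [NTV] and Campos–Jenssen–Michelen–Sahasrabudhe [CJMS] proved $\mathbb P(N(\lambda_{i+1}-\lambda_i)\le s)=O(s)$, for polynomially and exponentially small $s$ respectively. This bounds the minimum gap below by $N^{-2-o(1)}$, whereas the predicted order is $N^{-3/2}$.
* Level repulsion with the optimal exponents was proved for smooth entries in [ESY1] and [BEYY, Appendix B].

### New results

**Theorem 1.** *Let $H$ be any generalized Wigner matrix. Fix a finite set $\Psi$ of smooth, even, compactly supported functions $\mathbb R\to[0,1]$. Uniformly over $\psi_1,\dots,\psi_{N-1}\in\Psi$,*
$$
\mathbb E\prod_{i=1}^{N-1}\bigl(1-\psi_i(\Delta_i(H))\bigr)-\mathbb E\prod_{i=1}^{N-1}\bigl(1-\psi_i(\Delta_i(G))\bigr)\longrightarrow0 .
$$

The products run over the whole spectrum, including the edges.

**Corollary 2.** *Let $H$ be any generalized Wigner matrix.*

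*(a) If $\beta=1$, then $\sum_{i=1}^{N-1}\delta_{\Delta_i}$ converges to a Poisson process on $[0,\infty)$ with intensity $u\,du/8$. In particular,*
$$
\mathbb P\Bigl(N^{3/2}\min_{1\le i<N}(\lambda_{i+1}-\lambda_i)>x\Bigr)\to e^{-x^2/16}\qquad(x\ge0).
$$

*(b) For $\beta=1,2$, the process $\sum_i\delta_{(\Delta_i,\lambda_i)}$ converges on $[0,\infty)\times(-2,2)$ to a Poisson process with intensity $(48\pi^\beta)^{-1}u^\beta(4-x^2)^{1+\beta/2}\,du\,dx$.*

*(c) For $\beta=1,2$ and $0<\alpha<1/2$, the Kolmogorov distance between the laws of $\min_{\alpha N\le i\le(1-\alpha)N}\Delta_i$ for $H$ and for $G$ tends to zero.*

Part (a) gives the statement about sign matrices in the abstract. Part (b) answers Bourgade's question, and part (c) is the strong form of Zhang's conjecture.

Let $\mathcal N_A(E,s)$ be the number of eigenvalues of $A$ in $[E-s,E+s]$. Let $d_k=k+\beta k(k-1)/2$, the real dimension of the space of $k\times k$ matrices of our symmetry class.

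**Theorem 3.** *Fix $1\le k\le l$ and $\varepsilon>0$. For large $N$, all $E\in\mathbb R$ and all $N^{-1/2}\le s\le r\le1$,*
$$
\mathbb P\bigl(\mathcal N_{NH}(E,s)\ge k,\ \mathcal N_{NH}(E,r)\ge l\bigr)\le N^\varepsilon (s/r)^{d_k}r^{d_l}.
$$

### Method

Huang, Landon and Yau [HLY] showed that level repulsion can be pulled back from a matrix with a small Gaussian component to the original matrix. They use a variance-preserving flow, a continuity lemma of Bourgade and Yau [BY], and eigenvector delocalization.

We apply their idea repeatedly, at times far below the relaxation time of Dyson Brownian motion. At such times the Gaussian component acts on a close pair of eigenvalues as a heat flow on $2\times2$ matrices. A test function of the gap can therefore be replaced by a slightly smoother one, and the smoother function permits a longer flow. After boundedly many steps we are almost at the mean spacing, where a short relaxation argument applies.

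This works above the scale $N^{-3/2}$, which is the effect of one entry on one eigenvalue. In the real case the smallest gaps lie exactly at that scale. Section 6 reaches it by resampling a few diagonal entries and showing that eigenvectors have no lattice structure.

## 2. Preliminaries

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-\infty})$, that is, $O(N^{-D})$ for every $D$. We write $\xi\prec\zeta$ if $|\xi|\le N^\varepsilon\zeta$ w.o.p. for every $\varepsilon>0$, and use the same notation for deterministic quantities. In exponents $C\varepsilon$, the constant $C$ does not depend on $\varepsilon$.

We use the following known results.

1. *Delocalization and rigidity* ([EYY]; [EKYY, Theorem 2.3 and §7]). Let $\gamma_j$ be the $j/N$-quantile of the semicircle law, and $\hat\jmath=\min(j,N+1-j)$. Simultaneously for all unit eigenvectors $u$ of $H$ and all $j$,
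$$
\|u\|_\infty^2\prec N^{-1},\qquad|\lambda_j-\gamma_j|\prec N^{-2/3}\hat\jmath^{-1/3}.\tag{1}
$$
2. *The Gaussian limits.* For $H=G$, Corollary 2(a) is [FTW, Theorem 1] after rescaling, and Corollary 2(b) is contained in [B, Theorem 1.2].
3. *Dyson Brownian motion* has a unique strong solution from any initial condition, with no collisions at positive times [AGZ, §4.3].
4. *The Brascamp–Lieb inequality* [BL]. For a probability density $e^{-\mathcal H}$ on a convex domain with $\nabla^2\mathcal H>0$, we have $\operatorname{Var}F\le\mathbb E\langle\nabla F,(\nabla^2\mathcal H)^{-1}\nabla F\rangle$.

### Admissible matrices

We work in units where the mean spacing is of order one. Call $X$ *admissible* if $X=\theta NH$, with $H$ generalized Wigner and $\theta\asymp1$ deterministic. For $\sigma^2\le N^{1/2}$ and $Z$ independent of $X$, define
$$
X^{[\sigma]}_e=\Bigl(1-\sigma^2\frac{\operatorname{Var}Z_e}{\operatorname{Var}X_e}\Bigr)^{1/2}X_e,\qquad X_\sigma=X^{[\sigma]}+\sigma Z .
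$$
The matrix $X_\sigma$ has the same variances as $X$. In each row of $X^{[\sigma]}$ the variances sum to $\theta^2N^2-\sigma^2(N-1+2/\beta)$. Hence both matrices are admissible, as is $X+\sigma Z$. We iterate these operations only boundedly many times, so all constants stay uniform.

For a matrix $A$ with eigenvalues $x_1\le\dots\le x_N$, put $g_i=x_{i+1}-x_i$ and $\bar x_i=(x_i+x_{i+1})/2$. Call $i$ *$r$-isolated* if $|x_j-\bar x_i|>r$ for all $j\ne i,i+1$.

Write $A=\sum_eA_eB_e$, so that $B_e$ has at most two nonzero entries, each of modulus one. Let $\partial_e=\partial/\partial A_e$ and $R(z)=(A-z)^{-1}$. Define
$$
\mathcal L=\mathcal L(A)=1+N\sup_{E\in\mathbb R}\max_{a,b}|R_{ab}(E+\mathrm i)|\le N+1 .
$$
By (1), every unit interval contains $\prec1$ eigenvalues of an admissible $X$. Delocalization then gives $\mathcal L(X)\prec1$.

### Derivative bounds

**Lemma 4.** *Let $A$ be deterministic and let $\ell=C\mathcal L\log N$, with $C$ a large constant.*

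*(a) We have $\mathcal N_A(E,1)\le2\mathcal L$, and $\sum_j1/\max(|x_j-E|,r)\le\ell/r$ for $0<r\le1$.*

*(b) If $|y|\le N/(4\mathcal L)$, then $\mathcal L(A+yB_e)\le2\mathcal L$ and $|x_j(A+yB_e)-x_j(A)|\le4\mathcal L|y|/N$.*

*(c) If $|\operatorname{Im}z|\le1$ and $\operatorname{dist}(z,\operatorname{spec}A)\ge\eta$ with $\eta\le1$, then $|\partial_e^k\operatorname{Tr}R(z)|\le C\eta^{-1}(\mathcal L/(N\eta))^k$ for $k=1,2,3$.*

*Proof.* For any orthonormal eigenbasis $(u_j)$,
$$
\sum_j\frac{|u_j(a)|^2}{(x_j-E)^2+1}=\operatorname{Im}R_{aa}(E+\mathrm i)\le \frac{\mathcal L}N.\tag{2}
$$
Summing over $a$ gives the first claim of (a). Splitting the line into unit intervals gives the second.

The first claim of (b) follows from the resolvent identity. By (2), unit eigenvectors along the segment from $A$ to $A+yB_e$ satisfy $\|u\|_\infty^2\le2\mathcal L/N$. First-order perturbation theory gives the second claim.

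For (c), let $z_0=\operatorname{Re}z+\mathrm i$, so that $|x_j-z_0|\le3|x_j-z|/\eta$. By (2), Cauchy–Schwarz and the identity $R(z)=R(z_0)+(z-z_0)R(z)R(z_0)$,
$$
|R(z)_{ab}|\le \frac{7\mathcal L}{N\eta},\qquad |(R(z)^2)_{ab}|\le \frac{9\mathcal L}{N\eta^2}.
$$
Now use $\partial_e^k\operatorname{Tr}R=(-1)^kk!\operatorname{Tr}[R^2B_e(RB_e)^{k-1}]$. ∎

Fix a smooth even $\phi$ with $\mathbf 1_{[-1,1]}\le\phi\le\mathbf 1_{(-2,2)}$, and let $n_s(A,E)=\operatorname{Tr}\phi((A-E)/s)$. For $s\le1$ and $j+k\le3$,
$$
|\partial_E^j\partial_e^kn_s|\le C\mathcal L^3s^{-j}(Ns)^{-k}.\tag{3}
$$
For $k=0$ this follows from Lemma 4(a). For $k\ge1$, insert Lemma 4(c) into the Helffer–Sjöstrand formula. Use an almost analytic extension of $\phi^{(j)}((\cdot-E)/s)$ that is supported in $|\operatorname{Re}z-E|\le2s$, $|\operatorname{Im}z|\le s$, and whose $\bar\partial$-derivative is $O(s^{-5}|\operatorname{Im}z|^4)$.

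**Lemma 5.** *For $0<t\le1/10$, let*
$$
\chi_i(A)=\phi(g_i^2/t^2)\,\phi\bigl(4n_{10t}(A,\bar x_i)-8\bigr).
$$
*Then $\chi_i$ is smooth, and it equals $1$ if $g_i\le t$ and $i$ is $20t$-isolated. On its support, $g_i\le2t$, the function $g_i^2$ is smooth, and*
$$
|\partial_e^k\chi_i|+|\partial_e^k(g_i^2/t^2)|\le C\mathcal L^C(Nt)^{-k}\qquad(k=1,2,3).
$$

*Proof.* If $g_i\le t$ and $i$ is $20t$-isolated, then $n_{10t}(A,\bar x_i)=2$ and so $\chi_i=1$.

At a point $A$ of the support, $g_i\le2t$ and $n_{10t}(A,\bar x_i)\le5/2$, so $i$ is $10t$-isolated. Fix $E_0=\bar x_i(A)$. The circle $|z-E_0|=2t$ encloses exactly $x_i,x_{i+1}$ and has distance at least $t$ from the spectrum. Near $A$ we therefore have $\bar x_i=E_0+p_1/2$ and $g_i^2=2p_2-p_1^2$, where
$$
p_j=-\frac1{2\pi\mathrm i}\oint(z-E_0)^j\operatorname{Tr}R(z)\,dz .
$$
Lemma 4(c) gives $|\partial_e^kp_j|\le Ct^j(\mathcal L/(Nt))^k$. The chain rule and (3) finish the proof. ∎

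### The continuity lemma

The next lemma is a variant of the one in [BY] and [HLY].

**Lemma 6.** *Let $X$ be admissible and $\sigma^2\le N^{1/2}$. Let $F$ be $C^3$, with $|\partial_e^kF|\le N^C$ for $0\le k\le3$. Fix $\varepsilon>0$ and set*
$$
M(A)=\max_e\sup_{|y|\le N^{1/2+\varepsilon}}|\partial_e^3F(A+yB_e)|.
$$
*Then*
$$
|\mathbb EF(X_\sigma)-\mathbb EF(X)|\le C\sigma^2N^{5/2+3\varepsilon}\sup_{\sigma'\le\sigma}\mathbb EM(X_{\sigma'})+O(N^{-\infty}).
$$

*Proof.* Put $\xi_e=X_e^{[\sqrt t]}$. Gaussian integration by parts gives
$$
\frac d{dt}\mathbb EF(X_{\sqrt t})=\frac12\sum_e\operatorname{Var}(Z_e)\,\mathbb E\Bigl[\partial_e^2F(X_{\sqrt t})-\frac{\xi_e}{\mathbb E\xi_e^2}\,\partial_eF(X_{\sqrt t})\Bigr].
$$
Expand the $e$-th term in $\xi_e$ around $\xi_e=0$. Since $\xi_e$ is centered and independent of all the other variables, the terms with first and second derivatives cancel in expectation. The remainder is at most $|\xi_e|+|\xi_e|^3/\mathbb E\xi_e^2$ times the supremum of $|\partial_e^3F|$ on the segment. Finally, $\mathbb E\xi_e^2\asymp N$, we have $|\xi_e|\le N^{1/2+\varepsilon}$ w.o.p., and there are at most $N^2$ coordinates. ∎

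### Perturbation of a close pair

Let $d=\beta+1$. For a $2\times2$ matrix $M$, define
$$
\pi(M)=(M_{22}-M_{11},\ 2\operatorname{Re}M_{12},\ 2\operatorname{Im}M_{12})\in\mathbb R^d,
$$
omitting the last entry if $\beta=1$. The gap between the two eigenvalues of $M$ is $|\pi(M)|$.

**Lemma 7.** *Let $(u_j)$ be an ordered orthonormal eigenbasis of $A$, and let $U_i=(u_i,u_{i+1})$. Suppose $V$ is self-adjoint, $|\langle u_j,Vu_k\rangle|\le v$ for all $j,k$, and $v\ell\le1/2$.*

*(a) For all $j$, $|x_j(A+V)-x_j(A)|\le v\ell$.*

*(b) Suppose $i$ is $r$-isolated for $A$, where $r\le1$, $g_i(A)\le r/2$ and $v\ell\le r/20$. Then*
$$
\bigl|\,g_i(A+V)-|\pi(U_i^*(A+V)U_i)|\,\bigr|\le16v^2\ell/r .
$$

*(c) If $\|w\|=1$ and $\|(A+V-E)w\|\le1$, then $\sum_{j:|x_j-E|\le6}|\langle u_j,w\rangle|^2\ge1/2$.*

*Proof.* Work in the basis $(u_j)$, and let $\Omega=\operatorname{diag}(\max(|x_j-E|,r))$. By Lemma 4(a) and Cauchy–Schwarz,
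$$
|\langle w',Vw\rangle|\le v\|w'\|_1\|w\|_1,\qquad \|w\|_1^2\le(\ell/r)\langle w,\Omega w\rangle.\tag{4}
$$

(a) Take $r=1$ and $E=x_j$. Then $A-v\ell\Omega\le A+V\le A+v\ell\Omega$. The maps $x\mapsto x\pm v\ell\max(|x-E|,1)$ are increasing, so the min-max principle gives the claim.

(b) Take $E=\bar x_i$, $P=U_iU_i^*$ and $Q=1-P$. By (4),
$$
|\langle Qw,VQw\rangle|\le\tfrac14\langle Qw,\Omega Qw\rangle,\qquad
2|\langle Pw,VQw\rangle|\le\tfrac14\langle Qw,\Omega Qw\rangle+\frac{8v^2\ell}r\|Pw\|^2 .
$$
Thus $A+V$ lies between the two block matrices
$$
\bigl(P(A+V)P\pm8v^2\ell/r\bigr)\oplus Q\bigl(A\pm\tfrac12\Omega\bigr)Q .
$$
The eigenvalues of the first block lie in $(E-r/2,E+r/2)$. The second block has $i-1$ eigenvalues below this interval and all the others above it. Apply min-max again.

(c) Let $S=\langle w,|A-E|w\rangle$. Apply (4) with $r=1$ and $w'=\operatorname{sgn}(A-E)w$. This gives $S\le1+v\|w\|_1^2\le1+(S+1)/2$. Hence $S\le3$, and Markov's inequality gives the claim. ∎

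By invariance of $Z$, the entry bound holds w.o.p. for $V=\sigma Z$ with $v=\sigma\log N$.

## 3. Level repulsion

**Lemma 8.** *Let $A$ be deterministic, $s\le1$ and $\sigma\ell\log N\le1/2$. For fixed $k$,*
$$
\mathbb P(\mathcal N_{A+\sigma Z}(E,s)\ge k)\le C\mathcal L^C(s/\sigma)^{d_k}+O(N^{-\infty}).
$$

*Proof.* We may take $A$ diagonal. Let $M=A+\sigma Z-E$ and $J=\{j:|x_j-E|\le6\}$, so that $|J|\le12\mathcal L$. On the event in question there is an $N\times k$ isometry $U$ with $\|MU\|\le s$. Write $U_S$ for its submatrix with rows in $S$.

Outside an event of probability $O(N^{-\infty})$, Lemma 7(c) gives $U_J^*U_J\ge1/2$. By Cauchy–Binet, some $k$-subset $S\subset J$ has $|\det U_S|^2\ge(24\mathcal L)^{-k}$. The singular values of $U_S$ are at most one, so $\|U_S^{-1}\|^2\le(24\mathcal L)^k$.

Fix $S$, and condition on all entries of $Z$ outside the $S\times S$ block. Suppose two values $M,M'$ both admit isometries $U,U'$ satisfying these two norm bounds. Then
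$$
U_S'^*(M-M')_{SS}U_S=U'^*(MU)-(M'U')^*U ,
$$
so $\|(M-M')_{SS}\|\le2s(24\mathcal L)^k$. The admissible values of the block therefore lie in a set of this diameter, in a space of dimension $d_k$. The block has density at most $C\sigma^{-d_k}$. Sum over $S$. ∎

**Proof of Theorem 3.** We prove the bound for every admissible $X$. Let
$$
\mathcal A(s,r)=\{A:\mathcal N_A(E,s)\ge k,\ \mathcal N_A(E,r)\ge l\},\qquad p_X(s,r)=\mathbb P(X\in\mathcal A(s,r)).
$$
Fix a small $\delta>0$, put $\alpha=\delta/(d_k+2)$, and let $\varepsilon$ be much smaller than $\alpha$. Suppose that $s\ge N^{-1/2+\delta}$, $r\le1$ and $N^\alpha s\le\min(r,N^{-\delta})$. We claim that for some admissible $Y$,
$$
p_X(s,r)\le N^{C\varepsilon-\alpha d_k}\,p_Y(N^\alpha s,3r)+O(N^{-\infty}).\tag{5}
$$

Take $\sigma=N^{\alpha-\varepsilon}s$. Let $F(A)=h_k(n_s(A,E))\,h_l(n_r(A,E))$, where $h_j$ is smooth and $\mathbf 1_{[j,\infty)}\le h_j\le\mathbf 1_{[j-1/2,\infty)}$. Then $F=1$ on $\mathcal A(s,r)$, and $F$ is supported in $\mathcal A(2s,2r)$.

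By Lemma 4(b), changing one coordinate of an admissible matrix by at most $N^{1/2+\varepsilon}$ moves its eigenvalues by less than $s$, w.o.p. So (3) gives, w.o.p.,
$$
M(X_{\sigma'})\le N^\varepsilon(Ns)^{-3}\,\mathbf 1\{X_{\sigma'}\in\mathcal A(3s,3r)\}.
$$
Since $\sigma^2N^{-1/2}s^{-3}\le N^{2\alpha-\delta}=N^{-\alpha d_k}$, Lemma 6 yields
$$
p_X(s,r)\le p_{X_\sigma}(2s,2r)+N^{C\varepsilon-\alpha d_k}\sup_{\sigma'\le\sigma}p_{X_{\sigma'}}(3s,3r)+O(N^{-\infty}).
$$
By Lemma 7(a), w.o.p. the event $X_\sigma\in\mathcal A(2s,2r)$ forces $X^{[\sigma]}\in\mathcal A(N^\alpha s,3r)$. Conditioning on $X^{[\sigma]}$ and applying Lemma 8, we get
$$
p_{X_\sigma}(2s,2r)\le N^{C\varepsilon-\alpha d_k}\,p_{X^{[\sigma]}}(N^\alpha s,3r)+O(N^{-\infty}).
$$
This proves (5).

Now let $N^{-1/2+\delta}\le s\le r\le N^{-\delta}$. Iterate (5) $n$ times, where $n\le1/\alpha$ is maximal with $N^{n\alpha}s\le r$. For $\varepsilon$ small enough we obtain, for some admissible $Y$,
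$$
p_X(s,r)\le N^{2\delta}(s/r)^{d_k}\,\mathbb P(\mathcal N_Y(E,3^nr)\ge l)+O(N^{-\infty}).\tag{6}
$$
Taking $l=k$ and $r=N^{-\delta}$ gives $\mathbb P(\mathcal N_X(E,s)\ge k)\le N^{C\delta}s^{d_k}$, with $C$ depending only on $k$. This one-scale bound extends to all $s\ge N^{-1/2}$: by monotonicity for smaller $s$, and trivially for $s\ge N^{-\delta}$.

Inserting the one-scale bound, with $l$ in place of $k$, into (6) gives $p_X(s,r)\le N^{C\delta}(s/r)^{d_k}r^{d_l}$. The same estimate holds on the full range of $s$ and $r$. Indeed, if $r>N^{-\delta}$ we drop the condition at scale $r$, and otherwise we raise $s$ and $r$ to at least $N^{-1/2+\delta}$. Since $\delta$ is arbitrary, the theorem follows. ∎

As a consequence, for admissible $X$ and $N^{-1/2}\le s\le r\le1/2$,
$$
\mathbb E\#\{i:g_i\le s\}\prec Ns^d,\qquad
\mathbb E\#\{i:g_i\le s,\ i\text{ is not }r\text{-isolated}\}\prec Ns^dr^3.\tag{7}
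$$
To see this, assign to $i$ the point $E\in s\mathbb Z$ nearest to $\bar x_i$. Then $\mathcal N_X(E,s)\ge2$, and in the second case also $\mathcal N_X(E,2r)\ge3$. W.o.p. only the $O(N/s)$ points with $|E|\le CN$ occur, each for $\prec1$ indices. Now use $d_2=d+1$ and $d_3-d_2\ge3$.

## 4. Smoothing the test function

From now on, $\delta=1/100$ and $s_0=N^{-1/d}$, so that $\Delta_i(H)=g_i(NH)/s_0$. Let $\zeta$ be the image under $\pi$ of a $2\times2$ principal block of $Z$. It is a centered Gaussian vector in $\mathbb R^d$ with covariance $(4/\beta)I$.

For $\rho=0$ or $\rho\ge s_0$, define
$$
f_i^\rho(w)=\mathbb E\,\psi_i(|w+\rho\zeta|/s_0),\qquad \Phi_\rho(A)=\prod_i\bigl(1-f_i^\rho(g_i(A))\bigr).
$$
Here $f_i^\rho$ is a radial function on $\mathbb R^d$, which we also regard as an even function on $\mathbb R$. Theorem 1 concerns $\mathbb E\Phi_0(NH)$.

Put $s=\max(\rho,s_0)$ and $\mu=N^{-1}s^{-d}\le1$. Then
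$$
|\nabla^kf_i^\rho(w)|\le C_k\,\mu\,s^{-k}e^{-c|w|^2/s^2}.\tag{8}
$$
This is immediate for $\rho=0$. For $\rho\ge s_0$ it follows by differentiating the Gaussian kernel.

**Lemma 9 (adding a Gaussian component).** *Let $X$ be admissible, $N^{-1/2}\le s\le N^{-\delta}$ and $\sigma^2\le N^{1/2}$. Put $\omega=\sigma^2N^{-1/2}s^{-3}$. Then*
$$
|\mathbb E\Phi_\rho(X)-\mathbb E\Phi_\rho(X_\sigma)|\prec\omega^{1/4}+s^3 .
$$

*Proof.* We may assume $0<\omega\le1$. Set $\kappa=\omega^{1/4}$. Fix a small $\varepsilon>0$ and an integer $p\ge3+1/\varepsilon$. With $\chi_i$ from Lemma 5 at scale $t=N^\varepsilon s$, define
$$
W=\mu\sum_i\chi_i^p,\qquad F=e^{-\kappa W}\prod_i\bigl(1-f_i^\rho(g_i)\chi_i^p\bigr).
$$
We have $|F-\Phi_\rho|\le\kappa W+\sum_if_i^\rho(g_i)(1-\chi_i^p)$. By (7) and (8), every admissible $Y$ therefore satisfies
$$
\mathbb E|F(Y)-\Phi_\rho(Y)|\le N^{C\varepsilon}(\kappa+s^3).\tag{9}
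$$

If $h$ is smooth and even and $h(u)=\tilde h(u^2)$, then $\tilde h'(u^2)=\frac12\int_0^1h''(vu)\,dv$. Iterating this identity and using (8), we can write $f_i^\rho(g)=\mu\tilde h_i(g^2/s^2)$, where $\tilde h_i$ and its first three derivatives are bounded. Lemma 5 now gives, for $k=1,2,3$,
$$
|\partial_e^k(f_i^\rho(g_i)\chi_i^p)|+\mu|\partial_e^k\chi_i^p|\le N^{C\varepsilon}\mathcal L^C(Ns)^{-k}\,\mu\chi_i^{p-3}.
$$
Since $\chi_i^{p-3}\le N^{3\varepsilon}\chi_i^p+N^{-1}$, we have $\mu\sum_i\chi_i^{p-3}\le N^{3\varepsilon}(1+W)$. All factors in $F$ lie in $[0,1]$, so the Leibniz rule gives
$$
|\partial_e^3F|\le N^{C\varepsilon}\mathcal L^C(Ns)^{-3}(1+W)^3e^{-\kappa W}\le N^{C\varepsilon}\mathcal L^C(Ns)^{-3}\kappa^{-3}.
$$
As $W\le N$ and $\mathcal L\le N+1$, the first three derivatives are also polynomially bounded everywhere. Lemmas 6 and 4(b) give $|\mathbb EF(X)-\mathbb EF(X_\sigma)|\le N^{C\varepsilon}\omega\kappa^{-3}+O(N^{-\infty})$. Combine this with (9). ∎

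**Lemma 10 (integrating it out).** *Let $X$ be admissible, $s\le\sigma\le N^{-\delta}$ and $\rho'=\sqrt{\rho^2+\sigma^2}$. Then*
$$
|\mathbb E\Phi_\rho(X+\sigma Z)-\mathbb E\Phi_{\rho'}(X)|\prec(\sigma/s)^4\sigma^{3/4}.
$$

*Proof.* Put $r=\sigma^{1/4}$. Let $I$ be the set of $r$-isolated indices $i$ with $g_i(X)\le N^\varepsilon\sigma$. We first remove from both products the factors with $i\notin I$.

By Lemma 7(a) and (8), the indices with $g_i(X)>N^\varepsilon\sigma$ contribute $O(N^{-\infty})$. By (7) and (8), the other indices outside $I$ contribute in expectation at most
$$
N^{C\varepsilon}\mu N\sigma^dr^3=N^{C\varepsilon}(\sigma/s)^dr^3 .
$$

For $i\in I$, Lemma 7(b) gives
$$
\bigl|\,g_i(X+\sigma Z)-|(g_i(X),0)+\sigma\zeta_i|\,\bigr|\prec\sigma^2/r,\qquad\zeta_i=\pi(U_i^*ZU_i).
$$
Making this replacement in every factor costs at most $N^{C\varepsilon}(\mu/s)(\sigma^2/r)N\sigma^d=N^{C\varepsilon}(\sigma/s)^{d+1}\sigma/r$ in expectation.

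The pairs $\{i,i+1\}$ with $i\in I$ are disjoint. Given $X$, the $\zeta_i$ are therefore independent copies of $\zeta$. The conditional expectation of the resulting product is exactly $\prod_{i\in I}(1-f_i^{\rho'}(g_i(X)))$. Since $d+1\le4$ and $r^3=\sigma/r=\sigma^{3/4}$, the lemma follows. ∎

## 5. Relaxation, and the complex case

We need gap relaxation only on average, but over the whole spectrum. The proof uses the coupling of [BEYY], together with an $\ell^1$ form of the monotonicity of gaps under Dyson Brownian motion (see, for example, [MV]).

**Lemma 11.** *Let $X,Y$ be admissible with the same $\theta$, and let $T=N^{1/4}$. The spectra of $X+\sqrt TZ$ and $Y+\sqrt TZ$ can be coupled so that their gaps satisfy $\mathbb E\sum_i|g_i-g_i'|\prec NT^{-1/2}$.*

*Proof.* Start $x(t)$ and $y(t)$ from the spectra of $X$ and $Y$. Let both solve
$$
dx_k=\sqrt{2/\beta}\,db_k+\sum_{j\ne k}\frac{dt}{x_k-x_j}
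$$
with the same Brownian motions. At time $t$ they have the laws of the spectra of $X+\sqrt tZ$ and $Y+\sqrt tZ$. For $t>0$, the difference $h=x-y$ satisfies
$$
\dot h_k=\sum_{j\ne k}c_{jk}(h_j-h_k),\qquad c_{jk}=\frac1{(x_j-x_k)(y_j-y_k)}>0 .
$$
Let $q_k=h_{k+1}-h_k=g_k-g_k'$. Since $\frac d{dt}\|h\|_2^2=-2\sum_{j<k}c_{jk}(h_j-h_k)^2$, we have
$$
\int_0^T\sum_k\frac{q_k^2}{g_kg_k'}\,dt\le\|h(0)\|_2^2 .
$$

Next, write $\dot q_k=\sum_lK_{kl}q_l$. The off-diagonal coefficients are
$$
K_{kl}=\sum_{j>l}(c_{j,k+1}-c_{jk})\quad(l>k),\qquad K_{kl}=\sum_{j\le l}(c_{jk}-c_{j,k+1})\quad(l<k),
$$
and both are nonnegative. The column sum $\sum_kK_{kl}$ is the coefficient of $q_l$ in $\dot h_N-\dot h_1$, which equals $-\sum_{j\le l}c_{jN}-\sum_{j>l}c_{j1}\le0$. Hence $\|q(t)\|_1$ is nonincreasing. By Cauchy–Schwarz,
$$
T\|q(T)\|_1\le\int_0^T\|q\|_1\,dt\le\|h(0)\|_2\Bigl(\int_0^T\sum_kg_kg_k'\,dt\Bigr)^{1/2}.
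$$
By (1), each of $h_k(0)$, $g_k(t)$ and $g'_k(t)$ is $\prec(N/\hat k)^{1/3}$, and their moments are polynomially bounded. So $\mathbb E\|h(0)\|_2^2\prec N$ and $\mathbb E\sum_kg_kg_k'\prec N$, uniformly in $t\le T$. Take expectations. ∎

Set
$$
\rho_1=N^\delta s_0,\qquad\rho_*=N^{-\delta},\qquad\Lambda=\mathbb E\sum_if_i^{\rho_*}(g_i(NG)).
$$
The number $\Lambda$ depends on $N$ and linearly on $(\psi_i)$, but not on $H$. We will use the elementary bound
$$
0\le e^{-\sum a_i}-\prod(1-a_i)\le\max a_i\qquad(0\le a_i\le1/2).\tag{10}
$$

**Proposition 12.** *There is $c>0$ such that every admissible $X$ with $\theta=1+O(1/N)$ satisfies $\mathbb E\Phi_{\rho_1}(X)=e^{-\Lambda}+O(N^{-c})$.*

*Proof.* **Step 1: from $\rho_1$ to $\rho_*$.** Let $\rho_1<\rho_2<\dots<\rho_{501}=\rho_*$ be a geometric progression. Its ratio tends to infinity and is at most $N^{1/1000}$. Put $\sigma_j^2=\rho_{j+1}^2-\rho_j^2$. For admissible $Y$, Lemmas 9 and 10 give
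$$
\mathbb E\Phi_{\rho_j}(Y)=\mathbb E\Phi_{\rho_j}(Y^{[\sigma_j]}+\sigma_jZ)+O(N^{-c})=\mathbb E\Phi_{\rho_{j+1}}(Y^{[\sigma_j]})+O(N^{-c}).
$$
Indeed, $\omega\le N^{0.002-0.01}$ and $(\sigma_j/\rho_j)^4\sigma_j^{3/4}\le N^{0.004-0.0075}$. After 500 steps we have $\mathbb E\Phi_{\rho_1}(X)=\mathbb E\Phi_{\rho_*}(X')+O(N^{-c})$, where $X'$ is admissible with parameter $\theta'=1+O(1/N)$.

**Step 2: passing to $G$.** For $\rho=\rho_*$ we have $\mu\le N^{-1+3\delta}$. Apply Lemma 9 with $\sigma^2=N^{1/4}$ to both $X'$ and $\theta'NG$. Here $\omega=N^{-1/4+3\delta}$.

The matrices $X'^{[\sigma]}$ and $(\theta'NG)^{[\sigma]}$ have the same parameter $\theta$, so Lemma 11 applies to them. By (8), $\Phi_{\rho_*}$ is $CN^{-1+4\delta}$-Lipschitz in the $\ell^1$ norm of the gaps. Since $4\delta<1/8$, we get $\mathbb E\Phi_{\rho_*}(X')=\mathbb E\Phi_{\rho_*}(\theta'NG)+O(N^{-c})$.

By (8) we also have $|g\,(f_i^{\rho_*})'(g)|\le C\mu$. Replacing $\theta'$ by $1$ therefore costs $O(\mu)$.

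**Step 3: concentration for $G$.** The ordered eigenvalues of $NG$ have a density $e^{-\mathcal H}$ with
$$
\langle v,\nabla^2\mathcal H\,v\rangle\ge\beta\sum_i(v_{i+1}-v_i)^2/g_i^2 .
$$
This convexity in the gap variables is also the basis of [ESY2]. Cauchy–Schwarz and the Brascamp–Lieb inequality give
$$
\operatorname{Var}\sum_if_i^{\rho_*}(g_i)\le\beta^{-1}\,\mathbb E\sum_ig_i^2\,(f_i^{\rho_*})'(g_i)^2\le CN\mu^2\le CN^{-1+6\delta}.
$$
By (10), $\mathbb E\Phi_{\rho_*}(NG)=e^{-\Lambda}+O(N^{-c})$. ∎

Now let $X=NH$. Apply Lemma 10 to $X^{[\rho_1]}$ with $\rho=0$ and $\sigma=\rho_1$. The error is $\prec N^{4\delta}\rho_1^{3/4}\le N^{-1/5}$. Proposition 12 then gives
$$
\mathbb E\Phi_0(X_{\rho_1})=e^{-\Lambda}+O(N^{-c}).\tag{11}
$$

**Proof of Theorem 1 for $\beta=2$.** Here $s_0=N^{-1/3}$. Lemma 9 with $\rho=0$ and $\sigma=\rho_1$ has $\omega=N^{2\delta-1/6}$. Hence (11) gives $\mathbb E\Phi_0(NH)=e^{-\Lambda}+O(N^{-c})$ for every $H$, including $G$. ∎

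## 6. The real case

Let $\beta=1$, so that $s_0=N^{-1/2}$. Lemma 9 gives no information for $\rho=0$ and $\sigma=\rho_1$, and we need a different first step.

For $H=G$, the matrices $X_{\rho_1}$ and $X$ have the same law. So (11) gives $\mathbb E\Phi_0(NG)=e^{-\Lambda}+O(N^{-c})$. It remains to prove
$$
\mathbb E\Phi_0(NH)=e^{-\Lambda}+o(1).\tag{12}
$$

By [FTW], with probability bounded below no $\Delta_i(G)$ lies in the support of any $\psi\in\Psi$. Hence $\mathbb E\Phi_0(NG)$ is bounded below, and $\Lambda=O(1)$.

Let $\Sigma(X)=\sum_if_i^{\rho_1}(g_i(X))$. Its terms are $O(N^{-2\delta})$. Apply Proposition 12 to both $(\psi_i)$ and $(\psi_i/2)$, and use (10). This gives $\mathbb E(e^{-\Sigma/2}-e^{-\Lambda/2})^2=O(N^{-c})$. After decreasing $c$,
$$
\mathbb P(|\Sigma(X)-\Lambda|>N^{-c})=O(N^{-c}).\tag{13}
$$

### Eigenvectors have no lattice structure

Let $\xi_a=\sqrt NH_{aa}$ and $\varphi_a(t)=\mathbb Ee^{\mathrm it\xi_a}$. The next proof is a net argument in the style of Rudelson and Vershynin [RV].

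**Lemma 13.** *Fix $n\ge1$ and $0<\gamma<1/10$. W.o.p. the following holds for every $N\times n$ matrix $U$ whose columns are orthonormal eigenvectors of $H$, and every real symmetric $n\times n$ matrix $\Theta$ with $N^{-1}\le\|\Theta\|\le N^{1/10}$. If $y_a^{\mathsf T}$ are the rows of $\sqrt NU$, then*
$$
\frac1N\sum_a\bigl(1-|\varphi_a(y_a^{\mathsf T}\Theta y_a)|\bigr)\ge N^{-\gamma}\min(1,\|\Theta\|^2).
$$

*Proof.* Put $\kappa=N^{-\gamma/3}$, $h=N^{-1/4}$ and $L=N^\varepsilon$, where $\varepsilon$ is small in terms of $n$ and $\gamma$. By (1) we may restrict to the event that $\|H\|\le3$ and $|y_a|\le L$ for all $U$ and $a$. Write $\vartheta=\|\Theta\|$ and $\bar\vartheta=\min(1,\vartheta)$.

**Step 1: bad rows lie in a small set.** Let $\xi_a'$ be an independent copy of $\xi_a$, and put
$$
\|t\|_a=(1-|\varphi_a(t)|^2)^{1/2}=2^{-1/2}\bigl\|e^{\mathrm it(\xi_a-\xi_a')}-1\bigr\|_{L^2}.
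$$
This function is even, subadditive and $C$-Lipschitz. The moment assumptions give $\|t\|_a\ge c|t|$ for $|t|\le c$. So $\{t:\|t\|_a\le u\}$ meets any interval of length $c$ in a set of diameter at most $2u/c$. It therefore meets any interval $J$ in a set of measure at most $Cu(1+|J|)$.

We claim that
$$
\mathcal B_a(\Theta)=\{y\in\mathbb R^n:|y|\le2L,\ \|y^{\mathsf T}\Theta y\|_a\le2\kappa\bar\vartheta\}
$$
has volume at most $C\sqrt\kappa\,L^{n+1}$. Rotate so that $y^{\mathsf T}\Theta y=\pm\vartheta y_1^2+Q(y_2,\dots,y_n)$, and fix $y_2,\dots,y_n$. On $\sqrt\kappa\le|y_1|\le2L$, the derivative in $y_1$ has modulus at least $2\vartheta\sqrt\kappa$, and the range has length at most $4\vartheta L^2$. The section of $\mathcal B_a(\Theta)$ thus has measure at most
$$
2\sqrt\kappa+\frac{C\kappa\bar\vartheta(1+\vartheta L^2)}{\vartheta\sqrt\kappa}\le C\sqrt\kappa\,L^2 .
$$
Integrating over the other coordinates proves the claim.

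**Step 2: a net.** Suppose the asserted inequality fails for $U$ and $\Theta$. Since $1-|\varphi_a(t)|\ge\|t\|_a^2/2$, at least half of the indices $a$ satisfy $\|y_a^{\mathsf T}\Theta y_a\|_a\le\kappa\bar\vartheta$.

Let $\Theta'$ be the point nearest to $\Theta$ in a fixed $N^{-2}$-net of size $N^C$. Tile $\mathbb R^n$ by cubes of side $h$, and let $z_a$ be the center of the cube containing $y_a$. Because $\vartheta Lh+L^2N^{-2}=o(\kappa\bar\vartheta)$, for at least half of the indices this entire cube lies in $\mathcal B_a(\Theta')$.

By Step 1, the matrix $Y$ with rows $z_a^{\mathsf T}$ belongs to a deterministic family of size at most
$$
N^C\bigl(CL^{n+1}h^{-n}\kappa^{1/4}\bigr)^N.\tag{14}
$$
Moreover, $|z_a|\le2L$ and $Y^{\mathsf T}Y\ge N/2$. Rounding the eigenvalues, we also get
$$
\|HY-Y\Gamma\|_{\mathrm{HS}}^2\le Ch^2N\tag{15}
$$
for one of the $N^C$ diagonal matrices $\Gamma$ with entries in $h\mathbb Z\cap[-4,4]$.

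**Step 3: the probability of (15).** Fix such $Y$ and $\Gamma$. There is a set $B$ of at most $2\varepsilon N$ indices with $\sum_{b\in B}z_bz_b^{\mathsf T}\ge\varepsilon N/4$. Indeed, by Chebyshev's inequality, a random subset of density $\varepsilon$ has both properties with high probability.

Condition on all entries except the $H_{ab}=H_{ba}$ with $a\notin B$ and $b\in B$. The rows $W_a$ of $HY-Y\Gamma$ with $a\notin B$ are then independent. For $|\tau|\le N^{1/3}$ we have $|\tau\cdot z_b|=o(\sqrt N)$, and hence
$$
|\mathbb Ee^{\mathrm i\tau\cdot W_a}|\le\exp\Bigl(-\frac cN\sum_{b\in B}(\tau\cdot z_b)^2\Bigr)\le e^{-c\varepsilon|\tau|^2/4}.
$$
It follows that
$$
\mathbb Ee^{-|W_a|^2/(2h^2)}\le Ch^n\int|\mathbb Ee^{\mathrm i\tau\cdot W_a}|\,e^{-h^2|\tau|^2/2}\,d\tau\le C_\varepsilon h^n .
$$
By the exponential Markov inequality, (15) has probability at most $C_\varepsilon^Nh^{n(1-2\varepsilon)N}$.

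Multiplying by (14), the failure probability is at most $N^C(C_\varepsilon L^{n+1}h^{-2n\varepsilon}\kappa^{1/4})^N$. For small $\varepsilon$ and large $N$ this is less than $e^{-N}$. ∎

### Proof of (12)

Put $m=N^{1/25}$ and $r=N^{-1/10}$. Fix an integer $K\ge1$. Then fix $L=N^\varepsilon$, with $\varepsilon$ small in terms of $K$.

**Step 1: resampling.** Let $b_a$ be Bernoulli variables of mean $m/N$, and let $\xi_a'$ be copies of $\xi_a$, all independent of each other and of $X=NH$. Define
$$
\eta_a=b_a(\xi_a'-\xi_a),\qquad\widetilde X=X+\sqrt N\operatorname{diag}(\eta_a).
$$
Then $\widetilde X$ has the same law as $X$. By delocalization, the entries of $\widetilde X-X$ in an eigenbasis $(u_j)$ of $X$ are $\prec ms_0$.

Let $I$ be the set of $r$-isolated indices $i$ with $g_i(X)\le m^2s_0$. For $i\in I$, put $y_{ia}=\sqrt N(u_i(a),u_{i+1}(a))^{\mathsf T}$ and
$$
w_i=s_0^{-1}\pi(U_i^{\mathsf T}\widetilde XU_i)=(g_i(X)/s_0,\,0)+\sum_a\eta_a\,\pi(y_{ia}y_{ia}^{\mathsf T})\in\mathbb R^2 .
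$$
For $i\in I$ we have
$$
\bigl|\,g_i(\widetilde X)/s_0-|w_i|\,\bigr|\prec m^2s_0/r=N^{-0.32},\qquad |w_i-\mathbb E[w_i|X]|\prec\sqrt m.\tag{16}
$$
The first bound is Lemma 7(b). The second is Rosenthal's inequality, applied conditionally on $X$.

Let $J=\{i\in I:|\mathbb E[w_i|X]|\le L\sqrt m\}$, a set determined by $X$. For $i\in J$, put
$$
p_i=\psi_i(|w_i|),\qquad q_i=f_i^{\rho_1}(s_0w_i).
$$
By (16), w.o.p. every $i\in J$ has $g_i(\widetilde X)\le2L\sqrt m\,s_0$. Applying (7) to $\widetilde X$ gives $\mathbb E|J|\prec L^2m$.

Next apply (7) to $X$, noting that $m^4=N^{0.16}$ and $m^4r^3=N^{-0.14}$. With probability $1-O(N^{-c})$, we have $|I|\le N^{1/5}$ and every $i$ with $g_i(X)\le m^2s_0$ belongs to $I$. On this event, Lemma 7(a) and (16) show that w.o.p. every $i\notin J$ has $g_i(\widetilde X)\ge\sqrt m\,s_0=N^\delta\rho_1$. By (8), such indices contribute negligibly to $\Phi_0(\widetilde X)$ and $\Sigma(\widetilde X)$.

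Using (16) and (13), we conclude that outside an event $\mathcal E$ of probability $O(N^{-c})$,
$$
\Phi_0(\widetilde X)=\prod_{i\in J}(1-p_i)+o(1),\qquad\sum_{i\in J}q_i=\Lambda+o(1).\tag{17}
$$
The exponent $c$ does not depend on $\varepsilon$ or $K$.

**Step 2: comparing $p$ with $q$.** Let $\mathcal G$ be the event that $|J|\le L^3m$ and that Lemma 13 holds with $\gamma=\varepsilon$ for all $n\le4K$. It is determined by $X$, and $\mathbb P(\mathcal G)\to1$.

Condition on $X\in\mathcal G$. Take distinct $i_1,\dots,i_k\in J$ with $k\le2K$, and let $w=(w_{i_1},\dots,w_{i_k})\in\mathbb R^{2k}$. The pairs $\{i_j,i_j+1\}$ are disjoint. For $\tau=(\tau_1,\dots,\tau_k)\in(\mathbb R^2)^k$,
$$
\tau\cdot w=\text{const}+\sum_a\eta_a\,y_a^{\mathsf T}\Theta y_a,\qquad
\Theta=\bigoplus_{j=1}^k\begin{pmatrix}-\tau_{j1}&\tau_{j2}\\ \tau_{j2}&\tau_{j1}\end{pmatrix},
$$
where $y_a=(y_{i_1a},\dots,y_{i_ka})$. Note that $|\tau|/\sqrt k\le\|\Theta\|\le|\tau|$.

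Given $X$, the $\eta_a$ are independent, and $|\mathbb E[e^{\mathrm it\eta_a}|X]|\le1-\frac mN(1-|\varphi_a(t)|)$. Lemma 13 therefore gives
$$
|\mathbb E[e^{\mathrm i\tau\cdot w}|X]|\le\exp\Bigl(-\frac mL\min(1,|\tau|^2/k)\Bigr)\le e^{-L/k}\qquad\text{for }\ \frac L{\sqrt m}\le|\tau|\le L.\tag{18}
$$

As a function of $w$, the product $\prod_jp_{i_j}$ belongs to a fixed finite family of Schwartz functions. The product $\prod_jq_{i_j}$ is obtained from it by the Fourier multiplier $e^{-2N^{2\delta}|\tau|^2}$.

Apply Fourier inversion. The frequencies $|\tau|>L$ contribute $O(N^{-\infty})$ by Schwartz decay, and so do those in (18). The remaining ball $|\tau|<L/\sqrt m$ has volume $O((L^2/m)^k)$. Thus
$$
\mathbb E\Bigl[\prod_jq_{i_j}\Bigm|X\Bigr]=O\bigl((L^2/m)^k\bigr),\qquad
\mathbb E\Bigl[\prod_jp_{i_j}-\prod_jq_{i_j}\Bigm|X\Bigr]=O\bigl(N^{2\delta}(L^2/m)^{k+1}\bigr).
$$
Let $S_k$ denote the $k$-th elementary symmetric polynomial in variables indexed by $J$. Summing over at most $(L^3m)^k$ tuples gives, for $k\le2K$,
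$$
\mathbb E[\mathbf 1_{\mathcal G}S_k(q)]=O(L^{5k}),\qquad
\mathbb E[\mathbf 1_{\mathcal G}(S_k(p)-S_k(q))]=O(L^{5k+2}N^{-1/50})=o(1).\tag{19}
$$

**Step 3: inclusion–exclusion.** Let $k\le K$. Since $\max q_i=O(N^{-2\delta})$, (17) gives $S_k(q)=\Lambda^k/k!+o(1)$ outside $\mathcal E$.

Since $0\le q_i\le1$, we also have $S_k(q)^2\le C_K\sum_{j\le2K}S_j(q)$. By Cauchy–Schwarz and (19),
$$
\mathbb E[\mathbf 1_{\mathcal G\cap\mathcal E}S_k(q)]=O(L^{5K}N^{-c/2})=o(1).
$$
Together with (19), this shows that $\mathbb E[\mathbf 1_{\mathcal G}S_k(p)]=\Lambda^k/k!+o(1)$ for all $k\le K$.

The Bonferroni inequalities give $\bigl|\prod_{i\in J}(1-p_i)-\sum_{k<K}(-1)^kS_k(p)\bigr|\le S_K(p)$. Using (17) and the fact that $\widetilde X$ has the law of $NH$, we obtain
$$
|\mathbb E\Phi_0(NH)-e^{-\Lambda}|\le2\Lambda^K/K!+o(1).
$$
Since $\Lambda=O(1)$ and $K$ is arbitrary, (12) follows. All estimates were uniform in the choice of the $\psi_i$. This completes the proof of Theorem 1. ∎

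## 7. Proof of Corollary 2

Consider the point process $\sum_i\delta_{(\Delta_i,\gamma_i)}$ on $[0,\infty)\times[-2,2]$. By Theorem 1, its Laplace functionals for $H$ and for $G$ differ by $o(1)$ on nonnegative test functions that are smooth, even and compactly supported in the first variable and are step functions in the second. Every nonnegative continuous compactly supported function can be approximated uniformly, from above and from below, by such functions with a common compact support.

By rigidity, $\gamma_i$ may be replaced by $\lambda_i$. Parts (a) and (b) now follow from the Gaussian limits quoted in Section 2.

By (b) and rigidity, the minimum in (c) has the same limiting law for $H$ and for $G$. This law has a continuous distribution function, so the Kolmogorov distance tends to zero. ∎
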